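\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\vol}{{\rm vol}}
\newcommand{\df}{{\rm def}}
\newcommand{\Jac}{{\rm Jac}\,}
\newcommand{\Inv}{{\rm Inv}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\CC}{\mathbb{C}}

\begin{document}

\title{Spin networks and the volumes of the representations of hyperbolic 3-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The optimistic limit computes the volume of a given representation to ${\rm PSL}(2,\CC)$, but it does not tell which representations exist or which volumes occur. We answer both questions near the maximal volume, for closed hyperbolic 3-manifolds $M$ whose systole $s$ tends to infinity.

The representations of volume $\vol(M)-O(s)$ are classified by the geodesic spin networks in $M$, together with a rational function at each vertex. A network with spins $j_e$ and edge lengths $\ell_e$ gives the volume $\vol(M)-2\pi\sum j_e(j_e+1)\ell_e+O(1)$. Every network occurs, and all of these representations are isolated. A trivalent network gives exactly one representation. Under a transversality condition, any network gives as many representations as it has independent ${\rm SU}(2)$-intertwiners.
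\end{abstract}

\section{Introduction}\label{sec1}

The hyperbolicity equations of a hyperbolic 3-manifold $M$ usually have many solutions. Each one gives a representation $\rho:\pi_1(M)\to G={\rm PSL}(2,\CC)$, which has a volume. For closed oriented $M$, this is
$$\vol(\rho)=\int_M f^*(\text{volume form of }\HH),$$
where $f:\HH\to\HH$ is any smooth $\rho$-equivariant map. We call
$$\df(\rho):=\vol(M)-\vol(\rho)$$
{\it the deficit} of $\rho$. By the volume rigidity theorem of Gromov, Thurston and Goldman (see \cite{Du,FK}), the deficit is positive unless $\rho$ is the geometric representation.

For link groups, Cho \cite{Cho} showed that every boundary-parabolic representation gives a saddle point of the potential function of the Kashaev invariant, and that the optimistic limit at this point is the complex volume. Yoon \cite{Yo} gave a related formula for Dehn-filled manifolds. These formulas take the representation as their input. They leave open what the non-geometric solutions are, and what their volumes have to do with the geometry of $M$.

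One source of such solutions is well known. If $M$ has a very short geodesic of length $\ell$, the cone angle along it can be increased from $2\pi$ to $2\pi k$ by hyperbolic Dehn surgery theory \cite{NZ,HK}. The new holonomy is again a representation of $\pi_1(M)$, and by \cite{NZ} its deficit is about $\frac{\pi}{2}(k^2-1)\ell$. In the other direction, Soma \cite{So} and Francaviglia and Savini \cite{FS} proved rigidity theorems for deficits tending to zero when $\vol(M)$ stays bounded.

In this article, the manifolds have no short geodesics, and their volumes are unbounded. Throughout, $M_n=\Gamma_n\backslash\HH$ is a sequence of closed oriented hyperbolic 3-manifolds whose systoles $s_n$ tend to infinity. Any cofinal tower of regular covers of a closed hyperbolic 3-manifold is an example.

A {\it spin network} in $M_n$ is a graph of total length $O(s_n)$ with long and well separated geodesic edges. Each edge has a spin $j_e\in\{\frac12,1,\frac32,\ldots\}$, and at each vertex $v$ we require
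$$\Inv_v:=\Big(\bigotimes_{e\text{ at }v}{\rm Sym}^{2j_e}\CC^2\Big)^{{\rm SU}(2)}\neq0.$$
A {\it decoration} is a choice, at each vertex, of a rational function on the sphere of directions which has local degree $2j_e+1$ in the direction of $e$ and no other critical point. There are finitely many decorations, and at least one. A representation is {\it carried} by the decorated network if it has an equivariant map which looks like an isometry far from the graph, like the extension of $z^{2j_e+1}$ near an edge, and like the extension of the chosen function near a vertex. (The exact definitions are in Section \ref{sec23}.)

\begin{thm}\label{thmA}
Let $\rho_n:\Gamma_n\to G$ satisfy $\df(\rho_n)=O(s_n)$. Then a subsequence is carried by a decorated spin network. The decorated network is determined by this subsequence, up to moving the vertices a bounded distance.
\end{thm}

\begin{thm}\label{thmB}
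Fix a decorated spin network in $M_n$. For large $n$ there is a non-empty set $X_n$ of conjugacy classes of representations, of bounded cardinality, with the following properties.
\begin{enumerate}
\item A sequence $\rho_n$ is carried by the network if and only if $[\rho_n]\in X_n$ for all large $n$.
\item The classes in $X_n$ are isolated in ${\rm Hom}(\Gamma_n,G)/G$.
\item If the functions at all vertices are simple (Definition \ref{vertexf}), then $X_n$ is a single class.
\item If $[\rho_n]\in X_n$ and $\ell_e$ is the length of $e$ in $M_n$, then
\begin{equation}\label{main}
\vol(\rho_n)=\vol(M_n)-2\pi\sum_e j_e(j_e+1)\,\ell_e+O(1).
\end{equation}
The error is $o(1)$ if the network has no vertex.
\end{enumerate}
\end{thm}

The number of decorations, counted with multiplicity, is $\prod_v\dim\Inv_v$. Therefore, when all decorations of a network are simple, the network carries exactly
$$\prod_v\dim\Inv_v$$
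conjugacy classes. This condition is automatic at trivalent vertices, so a trivalent network carries exactly one class.

By the Peter--Weyl theorem, the numbers $\sum j_e(j_e+1)\ell_e$ are the eigenvalues of the length-weighted Casimir operator on the gauge-invariant functions of ${\rm SU}(2)$-connections on the graph. Each choice of spins contributes an eigenspace of dimension $\prod\dim\Inv_v$. Hence the top of the set of volumes reproduces this spectrum.

The appearance of spins has a precedent in physics. Gaiotto and Witten \cite{GW} model a knot colored by a spin by a singularity of a projective structure with trivial monodromy. The count of rational functions is due to Eisenbud and Harris \cite{EH}, Goldberg \cite{Go} and Scherbak \cite{Sc}. Our other tools are the natural maps of Douady and Earle \cite{DE} and of Besson, Courtois and Gallot \cite{BCG}, and the gluing method of Taubes and Donaldson with Kuranishi models (see \cite{DK}). The constants come from compactness arguments and are not effective. We make no claim about cusped manifolds or about the Chern--Simons part of the complex volume.

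The article is arranged as follows. Section \ref{sec2} introduces natural maps, rational functions and spin networks. Theorem \ref{thmA} is proved in Section \ref{sec3} and Theorem \ref{thmB} in Section \ref{sec4}. Section \ref{sec5} treats two examples, a closed geodesic and a crossing.

\section{Spin networks}\label{sec2}

We fix $o\in\HH$ and write $S^2=\partial\HH=\CC\cup\{\infty\}$. The letters $C$ and $c$ denote positive constants which do not depend on $n$.

\subsection{Natural maps}\label{sec21}

For $x\in\HH$, let $\nu_x$ be the visual probability measure on $S^2$. Let $\mathbf n_x(\xi)$ be the unit vector at $x$ pointing to $\xi$, and put $d_x(\xi,\eta)=|\mathbf n_x(\xi)-\mathbf n_x(\eta)|$. A measurable map $\varphi:S^2\to S^2$ is {\it diffuse} if $\varphi_*\nu_o$ has no atom. Its {\it natural map} $F_\varphi:\HH\to\HH$ sends $x$ to the unique solution $y$ of
\begin{equation}\label{bar}
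\int\mathbf n_y(\varphi(\xi))\,d\nu_x(\xi)=0.
\end{equation}
It is real analytic, $F_{\rm id}={\rm id}$, and $F_{h\varphi g}=hF_\varphi g$ for all isometries $g,h$. If $\varphi$ is continuous, it is the boundary value of $F_\varphi$. (See \cite{DE,BCG}.)

\begin{lem}\label{cont}
If diffuse maps $\varphi_i$ converge in measure to a diffuse map $\varphi$, then $F_{\varphi_i}\to F_\varphi$ in $C^\infty_{\rm loc}$. For $\varphi',\varphi''$ near $\varphi$, each $C^k$-distance of $F_{\varphi'}$ and $F_{\varphi''}$ on a fixed ball is $O(\int d_o(\varphi',\varphi'')\,d\nu_o)$.
\end{lem}

\begin{proof}
The $y$-derivative of the left side of (\ref{bar}) is $-(I-H)$, where $H=\int\mathbf n_y(\varphi)\mathbf n_y(\varphi)^T d\nu_x$. It is invertible because $\varphi$ is diffuse. All derivatives of the left side in $(x,y)$ are Lipschitz in $\varphi$ for the $L^1$-distance. Apply the implicit function theorem.
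\end{proof}

We measure how far $\varphi$ is from a M\"obius map, as seen from $x$, by
$$\beta_\varphi(x):=\inf_{h\in G}\int d_x(h\varphi(\xi),\xi)\,d\nu_x(\xi).$$
Note that $\beta_\varphi(x')\le e^{3d(x,x')}\beta_\varphi(x)$. We call the integral of $1-\Jac F_\varphi$ over a set its {\it energy}. The next lemma is the inequality of \cite{BCG} with its case of near equality.

\begin{lem}\label{jac}
We have $\Jac F_\varphi\le1$. For each $\epsilon>0$ there is $\delta(\epsilon)>0$ such that, if $\beta_\varphi(x)\ge\epsilon$, then $B(x,1)$ has energy at least $\delta(\epsilon)$.
\end{lem}

\begin{proof}
Assume $x=F_\varphi(x)=o$ and regard $S^2$ as the unit sphere of $T_o\HH$. Differentiating (\ref{bar}) gives $(I-H)\,dF_\varphi=2B$ with $B=\int\varphi(\xi)\xi^Td\nu_o$. Bessel's inequality gives $3BB^T\le H$.

Let $e_1=1,e_2,e_3$ be the elementary symmetric functions of the eigenvalues of $H$. Then $\det(I-H)=e_2-e_3$, $e_2^2\ge3e_3$ and $e_2\ge9e_3$. Hence
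$$\Jac F_\varphi(x)\le\frac{8\sqrt{e_3/27}}{e_2-e_3}\le\frac{8e_2}{9(e_2-e_3)}\le1 .$$
If the Jacobian tends to $1$, then $e_2/e_3\to9$, which forces $H\to I/3$. Then $\det B\to1/27$, so $3B$ approaches some $U\in{\rm SO}(3)$ and
$$\int|\varphi(\xi)-U\xi|^2d\nu_o=2-2\,{\rm tr}(U^TB)\to0.$$
Thus the Jacobian is bounded away from $1$ wherever $\beta_\varphi\ge e^{-3}\epsilon$. This proves the second claim.
\end{proof}

Fix a small $\epsilon_0>0$. Where $\beta_\varphi(x)\le\epsilon_0$, let $m_x\in G$ be the isometry which sends $x$ to $F_\varphi(x)$ and whose differential is the orthogonal part of $dF_\varphi(x)$. By Lemma \ref{cont},
\begin{equation}\label{osc}
|m^{-1}dm|_x=O(\beta_\varphi(x)),\qquad \int d_x(m_x^{-1}\varphi(\xi),\xi)\,d\nu_x=O(\beta_\varphi(x)).
\end{equation}
The first bound also holds for all derivatives.

\subsection{Rational functions}\label{sec22}

\begin{defi}\label{vertexf}
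Let $z_1,\ldots,z_m\in S^2$ be distinct, let $j_1,\ldots,j_m$ be spins, and put $k_i=2j_i+1$. A \textbf{vertex function} is a rational function $R$ with local degree $k_i$ at $z_i$ and no other critical point. We identify $R$ with $hR$ for $h\in G$.

It is \textbf{simple} if each holomorphic section of $R^*TS^2$ which has the form ${\rm const}+O((z-z_i)^{k_i})$ at every $z_i$ is equal to $X\circ R$ for a M\"obius vector field $X$.
\end{defi}

In other words, $R$ is simple if it has no non-trivial first-order deformation with the same critical points.

A vertex function has degree $d=1+\sum j_i$, and it is the same as a 2-plane of binary forms of degree $d$ lying in $m$ special Schubert cycles of codimensions $2j_i$. Such a plane has no base point, because these conditions already account for all $2d-2$ zeros of its Wronskian. The cycles meet in a finite set \cite{EH}, and simplicity means that they meet transversally. Pieri's rule then gives the following. (See also \cite{Go,Sc}.)

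\begin{pro}[\cite{EH}]\label{schubert}
For any distinct $z_i$ there are finitely many vertex functions. Counted with positive multiplicities, their number is $\dim\big(\bigotimes_i{\rm Sym}^{2j_i}\CC^2\big)^{{\rm SU}(2)}$. The simple ones are those of multiplicity one.
\end{pro}

We use cylindrical coordinates $(r,t,\vartheta)$ about the line from $0$ to $\infty$, in which the metric is $dr^2+\cosh^2r\,dt^2+\sinh^2r\,d\vartheta^2$.

\begin{lem}\label{decay}
Let $R$ be rational of degree at least two, and let $Y$ be the union of the rays from $o$ to its critical points.
\begin{enumerate}
\item $\beta_R(x)=O(e^{-2d(x,Y)})$.
\item Seen from the point at distance $t$ on the ray to a critical point of local degree $k$, and after composing with a M\"obius map, $R$ is within $O(e^{-t})$ of $z^k$ in $L^1$.
\item $F_{z^k}(r,t,\vartheta)=(U(r),kt,k\vartheta)$, where $U(0)=0$ and $U(r)-r+\log k$ is $O(e^{-2r})$ with all its derivatives.
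\end{enumerate}
\end{lem}

\begin{proof}
(1) The function $R$ is univalent on each disc whose radius is a small multiple of its distance to the critical set. So we may choose coordinates in which $R$ is univalent on the unit disc and $x$ lies above $0$ at height $h\asymp e^{-d(x,Y)}$. After a M\"obius map, $R(z)=z+O(z^3)$ on $|z|\le\frac12$, uniformly by the area theorem. Then
$$\int d_x(R(z),z)\,d\nu_x\le C\int_{|z|\le1/2}\frac{h|z|^3}{h^2+|z|^2}\cdot\frac{h^2\,d^2z}{(h^2+|z|^2)^2}+Ch^2=O(h^2).$$

(2) Rescale the expansion $R=z^k(1+O(z))$.

(3) The form of the map follows from the symmetries $z\mapsto az$, $\bar z$, $1/\bar z$. In the coordinate $\zeta=(z-1)/(z+1)$, the map $z^k$ is $k\zeta+O(\zeta^3)$, and $(r,0,0)$ lies above $0$ at height $e^{-r}$. Use the estimate in (1) and Lemma \ref{cont}.
\end{proof}

In particular, the views of $R$ from all points of $\HH$ form a precompact family of diffuse maps up to $G$, and all derivatives of $F_R$ are bounded.

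\subsection{Networks and the representations they carry}\label{sec23}

\begin{defi}
A \textbf{spin network} is a finite graph with a spin $j_e$ on each edge, together with a map to each $M_n$ which is geodesic on the edges. Vertices have valence at least three. The graph may be empty, and it may have circle components, which map to closed geodesics and count as edges. We require the following.
\begin{enumerate}
\item The total length is $O(s_n)$, and the length of each edge tends to infinity.
\item In the lift of the graph to $\HH$, the least distance between two distinct edges without a common vertex tends to infinity.
\item At each vertex $v$, in suitable frames, the directions of the edges converge to distinct points $z_{v,e}\in S^2$, and $\Inv_v\neq0$.
\end{enumerate}
A \textbf{decoration} is a choice of a vertex function $R_v$ for the data $(z_{v,e},j_e)$ at each $v$.
\end{defi}

A {\it viewpoint} is a sequence $g_n\in G$, defined along some subsequence. We often denote it by the points $x_n=g_no$. After passing to a further subsequence, the lifted graph moved by $g_n^{-1}$ converges to the empty set, to a line coming from an edge $e$, or to the star of rays at a vertex $v$. In these three cases, {\it the local model} is the identity, the map $z^{2j_e+1}$ about that line, and $R_v$ in the limiting frame.

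\begin{defi}
A sequence $\rho_n$ is \textbf{carried} by a decorated network if there are smooth $\rho_n$-equivariant maps $f_n:\HH\to\HH$ with the following property. For each viewpoint $g_n$ with local model $\varphi$, there are $h_n\in G$ such that $h_nf_ng_n\to F_\varphi$ in $C^\infty_{\rm loc}$.
\end{defi}

\section{From representations to networks}\label{sec3}

In this section, $\df(\rho_n)\le As_n$ for a constant $A$. Since $M_n$ contains an embedded ball of radius $s_n/2$, we have $\vol(\rho_n)>0$ for large $n$, so $\rho_n$ is non-elementary. A non-elementary representation of a lattice has a diffuse equivariant measurable map $\varphi_n:S^2\to S^2$. (See Section 2.2 of \cite{FS}.)

Put $F_n=F_{\varphi_n}$ and $\beta_n=\beta_{\varphi_n}$. The map $F_n$ is equivariant, and the total energy of $M_n$ is $\df(\rho_n)$. A {\it limit} of $\varphi_n$ from a viewpoint $g_n$ is a diffuse limit in measure of $h_n\varphi_ng_n$ for some $h_n\in G$. Along a given subsequence it is unique up to $G$.

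The following proposition is the key step. It shows that all limits are rational.

\begin{pro}\label{rational}
Let $o_n\in\HH$ and $r_n\to\infty$, and assume that the shells $\{|d(o_n,\cdot)-r_n|\le1\}$ have bounded energy. After passing to a subsequence, there are a number $d$ and sets $Z_n\subset S^2$ with $|Z_n|\le 2d-2$ such that the following holds.

From each viewpoint with $d(x_n,o_n)\le r_n/2$, a subsequence of $\varphi_n$ has a limit which is a rational function of degree at most $d$, and each critical point of this function is a limit of points of $g_n^{-1}Z_n$.

If the shells have energy less than $\delta(\epsilon_0)$, we can take $Z_n=\emptyset$.
\end{pro}

\begin{proof}
Let $\pi(\xi)$ be the point at distance $r_n$ on the ray $[o_n,\xi)$. Use $\pi$ to give $S^2$ the intrinsic metric of the sphere of radius $r_n$. Discs in this proof refer to this metric, which on a disc of bounded radius about $\xi$ is comparable to $d_{\pi(\xi)}$.

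By Lemma \ref{jac}, for each $\epsilon$ the set $\{\beta_n\circ\pi\ge\epsilon\}$ is covered by a bounded number of unit discs. After passing to a subsequence, the set for $\epsilon=\epsilon_0$ lies in finitely many discs $\Delta_i$ of a fixed radius, whose mutual distances tend to infinity. Under the last hypothesis of the proposition, no disc is needed.

Outside the discs $\Delta_i$, define
$$q_n(\xi):=m_{\pi(\xi)}(\xi).$$
By (\ref{osc}), $m_{\pi(\xi)}^{-1}q_n$ is $C^1$-close to the identity near $\xi$. Hence $q_n$ is an orientation-preserving local diffeomorphism with dilatation $1+O(\beta_n\circ\pi)$.

We now extend $q_n$ over $\Delta_i$. On a fixed annulus around $\Delta_i$, all derivatives of $m$ are bounded. So, after a M\"obius normalization, a subsequence of $q_n$ converges smoothly there to a local diffeomorphism $q$. Extend the Beltrami coefficient of $q$ smoothly over the disc, and let $w$ be an isothermal coordinate. Then $q\circ w^{-1}$ is meromorphic on the annulus, and Runge's theorem approximates it in $C^1$ by a rational function $P$. Use $P\circ w$ inside the annulus, and interpolate between $P\circ w$ and $q_n$ across it. For large $n$ the interpolation is a local diffeomorphism.

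We have obtained quasiregular maps $q_n:S^2\to S^2$ of bounded dilatation, with a bounded number of branch points counted with multiplicity. Let $Z_n$ be the branch set. By the Riemann--Hurwitz formula the degrees are bounded by some $d$.

Now take a viewpoint with $d(x_n,o_n)\le r_n/2$. The $d_{x_n}$-diameters of the unit discs tend to zero uniformly, and the density of $\nu_{x_n}$ varies by a bounded factor on each of them. Therefore $\beta_n\circ\pi\to0$ in $\nu_{x_n}$-measure, and the dilatation of $q_n$ tends to $1$ in the same sense. Write the Sto\"{\i}low factorization
$$q_ng_n=P_n\circ w_n,$$
where $P_n$ is rational and $w_n$ is quasiconformal and fixes $0,1,\infty$. Then $w_n\to{\rm id}$ uniformly.

Consider a unit disc at whose center $\beta_n\circ\pi<\epsilon$. By (\ref{osc}), for all $\xi$ outside a proportion $O(\sqrt\epsilon)$ of this disc, $\varphi_n(\xi)$ lies in the $q_n$-image of the concentric disc of radius two. Consequently, outside a set of $\nu_o$-measure $o(1)$,
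\begin{equation}\label{near}
\varphi_ng_n(\xi)=P_n(\xi_n)\quad\text{for some $\xi_n$ with }d_o(\xi_n,\xi)=o(1).
\end{equation}

Finally, pass to a subsequence on which the degree of $P_n$ is constant and the corresponding 2-planes of binary forms converge. Choosing convergent bases gives $h_n\in G$ such that $h_nP_n$ converges to a non-constant rational function $R$, locally uniformly off a finite set. The Wronskians converge, so the critical points of $R$ are limits of those of $P_n$. By (\ref{near}), $h_n\varphi_ng_n\to R$ in measure.
\end{proof}

Balls of radius less than $s_n/2$ embed in $M_n$. Hence, for any $o_n$, some $r_n\in[s_n/8,s_n/4]$ satisfies the hypothesis of Proposition \ref{rational}. In particular, every viewpoint has a subsequence with a rational limit.

\begin{proof}[Proof of Theorem \ref{thmA}]
{\it The vertices.} Call a viewpoint {\it singular} if its limit has a critical point. Let $o_n$ be singular. For large $n$, every shell about $o_n$ of radius at least $\sqrt{s_n}$ has energy at least $\delta(\epsilon_0)$, by the last claim of Proposition \ref{rational}. So $B(o_n,s_n/40)$ has energy at least $cs_n$, with $c$ universal.

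It follows that at most $A/c$ singular viewpoints can be pairwise $s_n/20$ apart in $M_n$. Choose a subsequence and such a family $o_n^1,\ldots,o_n^N$ with $N$ maximal. Apply Proposition \ref{rational} to each member with $r_n\ge s_n/8$, and obtain sets $Z_n^i$. Up to $\Gamma_n$ and subsequences, every singular viewpoint is within $s_n/20$ of some $o_n^i$. Thus the degrees of all limits are bounded.

Moreover, a viewpoint whose limit has at least three critical points stays at bounded distance from the center of an ideal triangle with vertices in some $Z_n^i$. There are finitely many such sequences of centers. Pass to a subsequence on which each of them has a limit, and on which their mutual distances in $M_n$ are bounded or tend to infinity. Keep those whose limits have at least three critical points, one from each class at bounded distance. These are the vertices $v$, and their limits are the functions $R_v$.

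{\it The edges.} From a viewpoint whose distance to the vertices tends to infinity, the limit has at most two critical points. So it is a M\"obius map, or it is $z^k$ with $k\ge2$ about some line, which we call its axis. Maps $z^{k'}$ of bounded degree can converge to $z^k$ up to $G$ only if eventually $k'=k$ and their axes converge.

Let $T_n\to\infty$ slowly. For a unit tangent vector $u$, let $e_n(u,k)$ be the $L^1$-distance up to $G$, seen from $u$, between $\varphi_n$ and the map $z^k$ whose axis is tangent to $u$. By the previous paragraph and compactness, there are $\epsilon_1>0$ and $\eta_n\to0$ with the following property: if $u$ is at least $T_n$ away from the vertices and $e_n(u,k)\le\epsilon_1$, then $e_n(u',k)\le\eta_n$ for some $u'$ near $u$. If $e_n(u,k)=o(1)$, then $u'$ can be taken $o(1)$-close to $u$.

Start from a vector with $e_n(u,k)=o(1)$, move forward by unit distance, correct the vector in this way, and repeat. This gives a pseudo-orbit of the geodesic flow whose jumps are uniformly $o(1)$. It follows the axes of the limits, and $k$ is constant along it.

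Each of these limits has only one axis. So two such pseudo-orbits which come within bounded distance of each other follow each other in both directions. Each unit step has energy bounded below, so after $O(s_n)$ steps a pseudo-orbit closes up or reaches the $T_n$-neighborhood of a vertex $v$. In the second case it arrives along the ray to a critical point of $R_v$ of local degree $k$, by Lemma \ref{decay}. Conversely, each such ray starts a pseudo-orbit, which must also end at a vertex.

A path in $\HH$ made of unit segments with bending $o(1)$ is uniformly $o(1)$-close to a geodesic. Replace the pseudo-orbits by the corresponding geodesic segments between vertices and by closed geodesics, with spins $j=(k-1)/2$. The total length is $O(s_n)$. Each closed geodesic has length at least $s_n$, so their number is bounded, and a subsequence has a fixed labelled graph.

Two lifted edges can stay at bounded distance only near a common vertex, again by the description of the limits. Proposition \ref{schubert} gives $\Inv_v\neq0$. We have thus obtained a decorated spin network whose local models are the limits of $\varphi_n$. By Lemma \ref{cont}, the maps $F_n$ show that it carries $\rho_n$.

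{\it Uniqueness.} Let $f_n$ and $f_n'$ be equivariant maps for two networks carrying $\rho_n$. The function $d(f_n,f_n')$ descends to $M_n$. Let it attain its maximum $D_n$ at $x_n$, and let $\varphi,\varphi'$ be the two local models there.

If $D_n\to\infty$, then $d(f_n,f_n')-D_n$ converges to $b\circ F_\varphi+b'\circ F_{\varphi'}$ for two Busemann functions $b,b'$. This limit is non-positive, but it tends to $+\infty$ along a generic ray. This is a contradiction.

So $D_n$ is bounded. With a common normalization, $F_\varphi$ and $F_{\varphi'}$ are then at bounded distance. Hence $\varphi=\varphi'$ and $D_n\to0$. The two networks therefore have the same local model from every viewpoint.
\end{proof}

\section{From networks to representations}\label{sec4}

In this section we fix a decorated spin network. We first construct an almost flat connection, and then describe all flat connections near it.

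\subsection{The approximate solution}\label{sec41}

A {\it field} on an oriented hyperbolic 3-manifold is an oriented Euclidean bundle $V$ of rank three, with a metric connection $\nabla^V$ and a $V$-valued 1-form $\theta$. The cross product makes $V\otimes\CC$ a bundle of Lie algebras ${\rm sl}(2,\CC)$ with a Hermitian metric, and
$$\nabla=\nabla^V+i\theta$$
is a $G$-connection on it. We denote the field by $\nabla$ and its curvature by $\Omega$. Flat fields correspond to equivariant maps $f:\HH\to\HH$ up to $G$, by $V=f^*T\HH$ and $\theta=df$.

Let $\nabla_0$ be the field of the identity map, and let $\nabla_v$ be the field of $F_{R_v}$. Where $\beta_\varphi$ is small, the isometries $m_x$ identify the field of $F_\varphi$ with $\nabla_0+\alpha$. By (\ref{osc}), $\alpha$ and its derivatives are $O(\beta_\varphi)$.

On a closed manifold, put
$$W(\nabla):=\int\theta^1\wedge\theta^2\wedge\theta^3+\tfrac12\,\theta\cdot{\rm Re}\,\Omega ,$$
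where the dot combines the wedge product with the complex bilinear scalar product. This is the imaginary part of the Chern--Simons functional. For a flat field it is the volume of the holonomy. We have ${\rm Re}\,\Omega=\Omega^V-\frac12[\theta\wedge\theta]$ and ${\rm Im}\,\Omega=d^V\theta$. Stokes' theorem then shows that the derivative of $W$ in the direction $a$ is
\begin{equation}\label{varW}
\tfrac12\,{\rm Im}\int a\cdot\Omega .
\end{equation}

Let $T=T_n$ tend to infinity slowly enough, and fix a small $c>0$. For a point of a lifted edge, let $\lambda$ be its distance to the other lifted edges, truncated at $s_n/10$. Let $\tau$ be a smoothing at unit scale of the function $\max(cT,\lambda/3-T)$ on the edges. Outside the balls $B(v,T/2)$, the tubes of radius $\tau+1$ about the edges are disjoint and embedded.

A ball of radius $s_n/5$ meets a bounded number of lifted edges. Since distinct edges diverge, the set $\{\lambda\le u\}$ has length $O(1+u)$ for $u<s_n/10$. Hence
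\begin{equation}\label{tau}
\int_{\rm edges}e^{-2\tau}\,dt\to0 .
\end{equation}

We define a field $\nabla_n$ on $M_n$ in three steps.
\begin{enumerate}
\item On the $(\tau+1)$-neighborhood of the graph, use the map $F_{R_v}$ up to distance $T$ from $v$. Use $F_{z^k}$, with $k=2j_e+1$, along the edge $e$ beyond distance $T+1$, and interpolate between the two maps. By Lemmas \ref{cont} and \ref{decay} they differ there by $O(e^{-T+CcT})$, apart from the error in the directions of the edges. Both errors are $O(e^{-2\tau})$ when $c$ is small and $T$ grows slowly.
\item Along the edges, change $U(r)$ by $O(e^{-2\tau})$ in the region $r\ge\tau-1$, so that it equals $r-\log k$ for $r\ge\tau$ beyond distance $T+2$ from the vertices. So far the field is flat.
\item On the outer shell of the neighborhood, the field is $\nabla_0+\alpha$ with $\alpha=O(e^{-2\tau})$. Multiply $\alpha$ by a cutoff function, which along the edges is a function of $r-\tau$. Use $\nabla_0$ on the rest of $M_n$.
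\end{enumerate}

\begin{lem}\label{approx}
From each viewpoint, $\nabla_n$ converges to the field of the natural map of the local model. Its curvature $\Omega_n$ tends to zero in $L^2$, and uniformly with all derivatives. Furthermore,
$$W(\nabla_n)=\vol(M_n)-2\pi\sum_ej_e(j_e+1)\ell_e+O(e^{CT}),$$
and the error is $o(1)$ if there is no vertex.
\end{lem}

\begin{proof}
The first claim follows from Lemma \ref{decay}. The curvature is $O(e^{-2\tau})$ and is supported on a shell of volume $O(e^{2\tau})$ per unit length, so the second claim follows from (\ref{tau}).

The balls $B(v,2T)$ contribute $O(e^{CT})$ to $W$. Along an edge outside these balls, the region $r\le\tau$ contributes
$$\pi\sinh^2\tau-\pi k^2\sinh^2(\tau-\log k)=\tfrac\pi2(k^2-1)+O(e^{-2\tau})$$
per unit length to $\vol(M_n)-W$. Note that $\frac\pi2(k^2-1)=2\pi j_e(j_e+1)$.

In the shell, $\theta=(dr,p\,dt,q\,d\vartheta)$, and up to sign the non-zero connection forms of $\nabla^V$ are $q\,dt$ and $p\,d\vartheta$. Here
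$$p=\tfrac12e^r+\mu e^{-r},\qquad q=\tfrac12e^r-\mu e^{-r},$$
where $\mu(r,t)$ runs from $k^2/2$ to $1/2$. We have $pq-\cosh r\sinh r=O(e^{-2r})$. Up to sign, the coefficient of $dr\wedge dt\wedge d\vartheta$ in $\theta\cdot{\rm Re}\,\Omega$ is
$$q(q_r-p)+p(p_r-q)=2\mu\mu_re^{-2r}.$$
So the shell contributes $O(e^{-2\tau})$ per unit length, and (\ref{tau}) completes the proof.
\end{proof}

\subsection{Linear estimates}\label{sec42}

For a field $\nabla$, let $d$ be the exterior covariant derivative on forms with values in $V\otimes\CC$, and put $D=d+d^*$. The Hodge star combined with complex conjugation interchanges $d$ and $\pm d^*$. Norms without a subscript are $L^2$-norms.

For $\nabla_0$, the formula of Matsushima and Murakami \cite{MM} writes $D^2$ as a non-negative operator plus a positive definite algebraic term. (See also Lemma 4.1 of \cite{BV}.) Therefore
\begin{equation}\label{MM}
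\|\omega\|\le C\|D\omega\|
\end{equation}
for compactly supported forms on any hyperbolic 3-manifold. The estimate persists for $\nabla_0+\alpha$ when $\alpha$ is uniformly small.

\begin{lem}\label{line}
The estimate (\ref{MM}) holds for the field of $F_{z^k}$, with a constant depending only on $k$. This is true on $\HH$, and on its quotient by any loxodromic element $\gamma$ with the same axis.
\end{lem}

\begin{proof}
It is enough to treat the quotients and forms of odd degree. The group $\CC^*=\{z\mapsto e^\zeta z\}$ acts on the field. Decompose forms under the compact group $\CC^*/\langle\gamma\rangle$, and measure norms per unit length of the axis.

If the lemma fails, there are forms $\omega_i$ of norm one, each transforming by a unitary character, with $D\omega_i\to0$. Since (\ref{MM}) holds for large $r$, a definite part of the norm lies in a fixed tube. By ellipticity, a subsequence converges locally to a form $\omega\ne0$. It has finite norm, satisfies $D\omega=0$, and transforms by a unitary character $\chi$.

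Integration by parts shows that each homogeneous part of $\omega$ is closed and coclosed. A non-zero parallel section has size at least $ce^{-r}$, so its norm is infinite. Hence the part of degree three vanishes, and $\omega=d\sigma$ for a function $\sigma:\HH\to{\rm sl}(2,\CC)$. It remains to choose $\sigma$ equivariant and of finite norm, because then $d^*d\sigma=0$ gives the contradiction $\omega=0$.

Let $w$ be the coordinate of the target, and put $E=w\partial_w$. The first cohomology of $\CC^*$ with coefficients in a non-trivial character vanishes. So, after adding a constant to $\sigma$,
$$\sigma(e^\zeta x)=\chi(\zeta)\,{\rm Ad}(e^{k\zeta})\,\sigma(x)+b\,({\rm Re}\,\zeta)\,E,$$
where $b=0$ unless $\chi=1$. Differentiating gives
\begin{equation}\label{two}
\omega(\partial_{\bar\zeta})=c_1\sigma+\tfrac b2E,\qquad \omega(\partial_\zeta)=c_2\sigma\pm k[E,\sigma]+\tfrac b2E ,
\end{equation}
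where the constants $c_1,c_2$ vanish exactly when $\chi=1$.

Restrict to the ray $(r,0,0)$ with $r\ge1$. There $e^r|\omega|\in L^2(dr)$, so the sizes of both expressions in (\ref{two}) are in $L^2(dr)$. Use the orthogonal basis
$$X_\pm=(w\pm1)^2\partial_w,\qquad X_0=(w^2-1)\partial_w,$$
whose sizes are comparable to $e^{\pm r}$ and $1$. Then $4E=X_+-X_-$. Write $\sigma=\sigma_+X_++\sigma_0X_0+\sigma_-X_-$. The radial component of $\omega$ gives $e^{2r}\sigma_+',\,e^r\sigma_0'\in L^2$, so $\sigma_+$ and $\sigma_0$ have limits at infinity.

We claim that both limits can be taken to be zero, and that $|[E,\sigma]|\in L^2$. If $\chi\ne1$, then (\ref{two}) gives $|\sigma|\in L^2$, and the claim follows. If $\chi=1$, then $b=0$ because $|E|\asymp e^r$, so $|[E,\sigma]|\in L^2$. The $X_+$-component of $[E,\sigma]$ is a non-zero multiple of $\sigma_0$, hence $\sigma_0\to0$. Subtracting a multiple of $E$ makes $\sigma_+\to0$.

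Hardy's inequality now gives $e^{2r}\sigma_+,\,e^r\sigma_0\in L^2$. The $X_0$-component of $[E,\sigma]$ is a non-zero multiple of $\sigma_++\sigma_-$, so $\sigma_-\in L^2$. Thus $e^r|\sigma|\in L^2(dr)$, as required.
\end{proof}

\begin{lem}\label{fred}
For $\nabla_n$ with $n$ large, and for each $\nabla_v$,
\begin{equation}\label{G}
\|\omega\|_{W^{1,2}}\le C\big(\|D\omega\|+\|\omega\|_{L^2(B)}\big),
\end{equation}
where $B$ is the union of the balls of a fixed radius about the vertices.
\end{lem}

\begin{proof}
Choose $r_0$ so that (\ref{MM}) applies outside the $r_0$-neighborhood of the graph. (For $\nabla_v$, the graph is the star $Y$.) Split $\omega$ by a function of the distance to the graph which goes linearly from $1$ at $r_0$ to $0$ at $r_1$. For large $r_1$, the commutator with $D$ can be absorbed.

Outside large fixed balls about the vertices, the field on the $r_1$-tubes is uniformly close to that of Lemma \ref{line}. Cut off the inner part of $\omega$ near these balls and apply that lemma. This bounds $\|\omega\|$. The fields have uniformly bounded geometry, so G{\aa}rding's inequality bounds the derivative.
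\end{proof}

We also need to fix the gauge with uniform bounds.

\begin{lem}\label{gauge}
For the same fields, bounded sections satisfy $\|\sigma\|_{C^{2,1/2}}\le C\|d^*d\sigma\|_{C^{0,1/2}}$. Consequently:
\begin{enumerate}
\item If $a_n\to0$ in $C^{1,1/2}(M_n)$, then $\nabla_n+a_n$ is gauge equivalent to $\nabla_n+a_n'$ with $d^*a_n'=0$ and $a_n'\to0$ uniformly.
\item If $\nabla_v+a$ is obtained from $\nabla_v$ by a gauge transformation $C^{2,1/2}$-close to the identity, and $d^*a=0$, then $a=0$.
\end{enumerate}
\end{lem}

\begin{proof}
If the estimate fails, Schauder theory and a suitable viewpoint give a bounded section $\sigma\ne0$ with $d^*d\sigma=0$, for the field of some $F_R$ with $R$ rational. Let $r_1,\ldots,r_m$ be the distances to finitely many lines containing the star of $R$.

Far from these lines, $d^*d=(\nabla^V)^*\nabla^V+2+O(\beta_R)$, so $\Delta|\sigma|\ge|\sigma|$. The functions $\cosh^{-2}r_i$ are superharmonic, and the maximum principle gives
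$$|\sigma|\le C\sum_i\cosh^{-2}r_i .$$
Hence $\int_{B(o,L)}|\sigma|^2=O(L)$. For a cutoff $\psi$ of slope $1/L$ supported in $B(o,2L)$, we obtain $\|d(\psi\sigma)\|^2=\|d\psi\otimes\sigma\|^2=O(1/L)$. Thus $\sigma$ is parallel. A non-zero parallel section cannot decay like $e^{-2r}$, so this is a contradiction.

On $M_n$, the operator $d^*d$ is then invertible with uniformly bounded inverse, and (1) follows from the implicit function theorem. In (2), write the transformation as $\exp\sigma$. Then $d^*d\sigma$ is quadratically small in $\sigma$, so $\sigma=0$.
\end{proof}

\subsection{Rigidity of a vertex}\label{sec43}

By (\ref{G}), the operator $D$ of $\nabla_v$ is Fredholm. Let $K_v$ and $K_v'$ be its $L^2$-kernels in odd and even degrees. The Hodge star shows that they have the same dimension. Since no non-zero parallel section is in $L^2$, the space $K_v$ consists of closed and coclosed 1-forms.

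\begin{pro}\label{rigid}
If $a$ is small in $W^{1,2}(\HH)$, the connection $\nabla_v+a$ is flat and $d^*a=0$, then $a=0$. If $R_v$ is simple, then $K_v=0$.
\end{pro}

\begin{proof}
Put $R=R_v$ and $F=F_R$, and let $Z$ be the critical set of $R$. By elliptic regularity, $a$ and its derivatives are uniformly small and tend to zero at infinity. In the flat trivialization of $\nabla_v$, write $a=u^{-1}du$ with $u:\HH\to G$. The map corresponding to $\nabla_v+a$ is $F'(x)=u(x)F(x)$.

On a small half-space about a point $\xi\notin Z$, the map $F'$ is locally $C^2$-close to isometries. It therefore sends geodesics to curves with small curvature and speed close to one. So it is a bi-Lipschitz embedding there, with constant tending to $1$ as the half-space shrinks. Hence $F'$ extends to a locally univalent meromorphic function $R'$ on $S^2\setminus Z$.

Fix $\epsilon>0$. Call $\xi$ {\it good for $x$} if its $d_x$-distance to the endpoints of the lines containing the rays of $Y$ is at least $\epsilon$. The ray $[x,\xi)$ is then at distance at least $t-C_\epsilon$ from $Y$ at time $t$. After a bounded time, its images under $F$ and $u(x)^{-1}F'$ are uniform quasi-geodesics. They are close for a long time if $a$ is small on a large ball about $x$. Therefore
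\begin{equation}\label{shadow}
\sup_{\xi\text{ good for }x}d_{F(x)}\big(u(x)^{-1}R'(\xi),R(\xi)\big)\to0 .
\end{equation}
This holds uniformly in $x$ as $a\to0$, and also for fixed $a$ as $x\to\infty$.

Let $x$ run along the ray to a critical point of local degree $k$, placed at $z=0$. By (\ref{shadow}), the Schwarzian derivative satisfies $z^2S(R')\to(1-k^2)/2$. So $R'$ is a ratio of two solutions of a differential equation with a regular singular point of exponent difference $k$. Since $R'$ is single-valued, it is meromorphic at $0$ with local degree $k$.

Thus $R'$ is a vertex function. There are only finitely many, so (\ref{shadow}) at $x=o$ shows that $R'=hR$ for some $h\in G$ when $a$ is small. Replace $u$ by $h^{-1}u$. The views of $R$ form a precompact family of diffuse maps, so (\ref{shadow}) now says that $u(x)$ is close to the identity in the metric at $F(x)$, uniformly in $x$. Lemma \ref{gauge}(2) gives $a=0$.

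For the second claim, write $a\in K_v$ as $d\sigma$, and regard $\sigma(x)$ as a M\"obius vector field. Along a ray $x_t$ from $x$ to a good point $\xi$, the derivative of $\sigma(x_t)(R(\xi))$ has size at most $C_\epsilon e^{-t/2}|a(x_t)|$ in the metric $d_{F(x)}$. So $\sigma(x_t)(R(\xi))$ has a limit $\dot R(\xi)$, and
\begin{equation}\label{shadow2}
\sup_{\xi\text{ good for }x}\big|\dot R(\xi)-\sigma(x)(R(\xi))\big|_{F(x)}\to0\qquad(x\to\infty).
\end{equation}
In particular, locally uniformly on $S^2\setminus Z$, the section $\dot R$ is within $o(h)$ of a holomorphic section on each disc of radius $h$. Hence $\dot R$ is holomorphic there.

At a critical point, choose a coordinate with $R=z^k$, and write $\dot R=\sum c_lz^l$. M\"obius fields contribute only to the terms $l=0,k,2k$. For the other $l$, (\ref{shadow2}) gives $|c_l|h^l=o(h^k)$ as $h\to0$. So $\dot R=c_0+O(z^k)$.

If $R$ is simple, then $\dot R=X\circ R$ for a M\"obius field $X$. By (\ref{shadow2}), $\sigma-X$ is bounded. It vanishes by Lemma \ref{gauge}, so $a=0$.
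\end{proof}

\subsection{The representations and their volumes}\label{sec44}

\begin{proof}[Proof of Theorem \ref{thmB}]
Put $K=\bigoplus K_v$ and $K'=\bigoplus K_v'$. Transplant their elements to $M_n$ by cutoffs supported in the balls $B(v,cT/2)$, where $\nabla_n=\nabla_v$. Let $\Pi$ be the map to $K$ given by the inner products with a transplanted orthonormal basis. Consider
$$L_n:W^{1,2}_{\rm odd}\oplus K'\to L^2_{\rm even}\oplus K,\qquad L_n(\omega,y')=(D\omega+y',\Pi\omega).$$
This operator has index zero, because $\chi(M_n)=0$ and $\dim K=\dim K'$.

We claim that $L_n$ has a uniformly bounded inverse. Otherwise there are unit vectors $(\omega_n,y_n')$ whose images tend to zero. Near each vertex, a weak limit satisfies $D\omega+y'=0$ with $\omega\perp K_v$ and $y'\in K_v'$, so it vanishes. Then $\omega_n\to0$ in $L^2(B)$ by Rellich's theorem, which contradicts (\ref{G}). The same argument, with the absence of parallel sections in $L^2$, gives
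\begin{equation}\label{three}
\|b\|_{W^{1,2}}\le C\|d^*b\|\qquad\text{for 3-forms }b .
\end{equation}

For $y\in K$, consider the equations
\begin{equation}\label{kur}
\Omega_n+D(a+b)+\tfrac12[a\wedge a]+y'=0,\qquad\Pi(a+b)=y,
\end{equation}
for a 1-form $a$, a 3-form $b$ and $y'\in K'$. The embeddings $W^{1,2}\subset L^4$ have uniformly bounded norms, and $\|\Omega_n\|\to0$. By the contraction principle, for $y$ in a fixed small ball there is a unique solution in a fixed small ball. It is holomorphic in $y$ and has norm $O(|y|+\|\Omega_n\|)$. Write $y'=\kappa_n(y)$.

The same construction for $\nabla_v$ gives a holomorphic map $\kappa_v$ from a ball in $K_v$ to $K_v'$. Weak limits of solutions on $M_n$ solve the equations for $\nabla_v$. Hence $\kappa_n\to\kappa:=\prod_v\kappa_v$ locally uniformly.

Suppose that $y'=0$. Then $d^*a=0$, and the curvature of $\nabla_n+a$ is $-d^*b$. The Bianchi identity gives
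$$\|d^*b\|^2\le C\|a\|_{L^4}\|b\|_{L^4}\|d^*b\|,$$
so $b=0$ by (\ref{three}). Thus the zeros of $\kappa_n$ correspond to the small $a$ for which $\nabla_n+a$ is flat and $d^*a=0$. The same holds for $\kappa_v$.

By Proposition \ref{rigid}, after shrinking the ball, $0$ is the only zero of $\kappa$. An isolated zero of a holomorphic map between spaces of equal dimension has positive degree $N$. So, for large $n$, the map $\kappa_n$ has at least one and at most $N$ zeros, and they tend to $0$. Let $X_n$ be the set of their holonomies. If all $R_v$ are simple, then $K=0$ and $X_n$ is a single class. This proves (3).

For these zeros, $a\to0$ in $W^{1,2}$. By elliptic regularity, $a\to0$ uniformly with all derivatives. So any sequence in $X_n$ is carried by the network, by Lemma \ref{approx}.

Conversely, let $\rho_n$ be carried by the network, with maps $f_n$. The field of $f_n$ and the field $\nabla_n$ have the same limits from all viewpoints. So on each unit ball there is a bundle isometry which makes their difference $o(1)$ with all derivatives, uniformly over $M_n$. The limiting fields have no non-trivial automorphism on any ball, since $F_\varphi$ has rank three on a dense set. Hence these isometries agree up to $o(1)$ on overlaps, and a partition of unity patches them together.

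The field of $f_n$ is now $\nabla_n+a_n$ with $a_n\to0$ uniformly with all derivatives. After the gauge transformation of Lemma \ref{gauge}(1), we have $Da_n=-\Omega_n-\frac12[a_n\wedge a_n]$. By (\ref{G}),
$$\|a_n\|_{W^{1,2}}\le C\big(\|\Omega_n\|+\|a_n\|_{L^\infty}\|a_n\|+\|a_n\|_{L^\infty}\big).$$
Therefore $a_n\to0$ in $W^{1,2}$, so $a_n$ comes from a zero of $\kappa_n$. This proves (1).

If a class of $X_n$ were not isolated for infinitely many $n$, a sufficiently small perturbation would give a carried sequence outside $X_n$. This proves (2).

Finally, integrating (\ref{varW}) from $\nabla_n$ to $\nabla_n+a_n$ gives $\vol(\rho_n)=W(\nabla_n)+o(1)$. By Lemma \ref{approx}, the error in (\ref{main}) is $O(e^{CT_n})$, and it is $o(1)$ if there is no vertex. By (1), this bound holds for the same sequence $\rho_n$ however slowly $T_n$ tends to infinity. Hence the error is bounded, which proves (4).
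\end{proof}

\section{Examples}\label{sec5}

\subsection{A closed geodesic}

Fix $\eta>0$, and let $\gamma_n$ be a closed geodesic of length $\ell_n\le(2-\eta)s_n$. If two of its lifts are at distance $u$, then $M_n$ has an essential loop of length at most $u+\ell_n/2$. So $u\ge\eta s_n/2$, and $\gamma_n$ with any fixed spin $j$ is a spin network. It carries exactly one class, of volume
$$\vol(M_n)-2\pi j(j+1)\ell_n+o(1).$$

The case $j=\frac12$ accounts for all positive deficits up to $(3\pi-\eta)s_n$. To see this, take any non-empty network and replace each edge by $2j_e$ parallel strands. Since $\Inv_v\ne0$, the strands can be joined at the vertices into closed curves without backtracking. We have $2\pi j(j+1)\ge\frac{3\pi}2\cdot2j$, so the main term of the deficit is at least $\frac{3\pi}{2}$ times the total length of these curves.

Unless the network is a single circle of spin $\frac12$, there are at least two curves, or there is one curve which visits a vertex twice. Paths without backtracking lift to quasi-geodesics, so in both cases the curves contain two essential loops. Their total length is then at least $2s_n$.

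Hence, in this range, the non-geometric representations correspond one-to-one to unoriented closed geodesics, and their volumes give the lengths of these geodesics up to $o(1)$.

\subsection{A crossing}

Consider a vertex with four edges of spin $\frac12$, whose directions are $0,1,\infty,p$ in some coordinate. The vertex functions are the cubic functions
$$R(z)=\frac{z^2(z+a)}{(2a+3)z-(a+2)},\qquad a^2+2(1+p)a+3p=0 .$$
(Compare \cite{Go}.) The discriminant of the quadratic equation is $4(p^2-p+1)$. So there are two simple vertex functions, unless the four directions span a regular ideal tetrahedron. This agrees with $\dim\big((\CC^2)^{\otimes4}\big)^{{\rm SU}(2)}=2$.

Now suppose that two closed geodesics of lengths $\ell_n$ and $\ell_n'$ cross at one point and form a spin network with spins $\frac12$. The four directions lie on a circle, so $p$ is real. Therefore the network carries exactly two conjugacy classes of representations. Both are isolated, and both have volume
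$$\vol(M_n)-\tfrac{3\pi}2(\ell_n+\ell_n')+O(1).$$

\end{document}
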